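# De Giorgi–Nash–Moser theory for stochastic PDEs with measurable transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of stochastically parabolic equations in divergence form are Hölder continuous when all leading coefficients, including those of the gradient noise, are only bounded and measurable. The exponent is deterministic. The Hölder norm has a finite $p$-th moment for exponents up to $c\,p^{-1}\log p$, and this order is optimal as $p\to\infty$. This solves the three open problems posed by Agresti, Sauerbrey and Veraar. The estimates hold in the interior and up to a rough Dirichlet boundary, and they allow critically singular drifts. We also prove a Harnack inequality, and global regularity for quasilinear equations with nonlinear transport noise.

## 1. Introduction

Consider
$$du=\operatorname{div}(a\nabla u)\,dt+\sigma^k\cdot\nabla u\,dw^k, \tag{1.1}$$
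where $a$ and $\sigma=(\sigma^k)_{k\ge1}\in\ell^2(\mathbb R^d)$ are bounded, progressively measurable, and satisfy
$$2a\xi\cdot\xi-\sum_k(\sigma^k\cdot\xi)^2\ge\delta|\xi|^2. \tag{1.2}$$
These conditions give existence and uniqueness in the variational theory [KR]. Gyöngy and Krylov [GK] recently extended that theory to critically singular lower order coefficients. To gain regularity, they assume Morrey bounds on $\nabla a$ and $\nabla\sigma$.

When $\sigma=0$, the De Giorgi–Nash–Moser theorem gives Hölder continuity with no assumption beyond (1.2). For (1.1), even almost sure continuity has remained open.

**Previous results.**

- Without gradient noise, Hölder continuity was proved in [KNP, DMH, HWW], and a Harnack inequality in [Wa].
- Under (1.2) alone, Dareiotis and Gerencsér proved boundedness [DG1]. They also proved a weak Harnack inequality with a logarithmic tail, and almost sure continuity at each *fixed* point [DG2].
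- Agresti, Sauerbrey and Veraar [ASV] proved Hölder continuity on the torus for measurable $a$ and $\sigma\in C_x^{3+\varepsilon}$. Their exponent is random in general, and their method gives no moment bounds.
- Gerencsér [Ge] proved Hölder continuity up to a $C^1$ boundary. He assumed $a\in C_x^{2+\varepsilon}$, $\sigma\in C_x^{3+\varepsilon}$, Hölder continuity of $\sigma$ in time, and finitely many noises.

In [ASV, §1.2] three problems are posed: to remove the regularity of $\sigma$, to obtain a deterministic exponent, and to obtain moment bounds. The last two were open even for smooth $\sigma$. We solve all three, and find the optimal order of the exponent in terms of the moment.

**Method.** The classical proof normalizes $u$ by its oscillation on a cylinder. Here that oscillation depends on the future, and its decay fails with positive probability at each scale.

We instead stop when the running oscillation crosses a given level. On a cylinder that is short in time, this gives a good-$\lambda$ inequality in the spirit of Burkholder and Gundy [BG]. Integrating it shows that high moments of the oscillation contract:
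$$E(\operatorname{osc}_{Q_{r/2}}u)^p\le p^{-c}\,E(\operatorname{osc}_{Q_r}u)^p .$$
For large $p$, the factor $p^{-c}$ outweighs the growth in the number of cylinders from one scale to the next.

The sharp factor requires a weak Harnack inequality with a polynomial tail. We obtain it by differentiating $L^q$ norms with a moving exponent, following the ideas of Gross [Gr] and of Borell's reverse hypercontractivity [Bo].

## 2. Results

The filtration $(\mathcal F_t)$ satisfies the usual conditions, the $w^k$ are independent Wiener processes, and $d\ge1$. All random fields are progressively measurable. We write $\|\cdot\|_2$ for the spatial $L^2$ norm.

On space-time sets, $C^\alpha$ refers to the distance $|t-s|^{1/2}+|x-y|$. Suprema and oscillations are essential ones. Norms and oscillations over empty sets are zero.

Fix $\delta,\beta\in(0,1)$ and $K\ge1$. Put
$$\mathcal E(\phi)=\sup_t\|\phi(t)\|_2^2+\iint|\nabla\phi|^2,\qquad \mathcal E_t(\phi)=\mathcal E(1_{(0,t)}\phi).$$
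For $W\ge0$, let $\|W\|_*$ be the least constant such that
$$\iint W\phi^2\le\|W\|_*\,\mathcal E(\phi)^{1-\beta}\Big(\iint\phi^2\Big)^{\beta},\qquad \phi\in C_c^\infty(\mathbb R^{1+d}). \tag{2.1}$$
By mollification and Fatou's lemma, (2.1) extends to compactly supported $\phi$ with $\mathcal E(\phi)<\infty$. The Hölder and Gagliardo–Nirenberg inequalities give
$$\|W\|_*\le C\|W\|_{L^s_tL^\ell_x}\quad\text{if }\ \ell\ge1,\quad \beta=1-\tfrac1s-\tfrac d{2\ell}.$$
So this norm covers the classical subcritical range.

Let $T$ be a bounded stopping time and $U$ a bounded open set. We consider adapted processes $u$ with paths in $C([0,T];L^2(U))\cap L^2(0,T;H^1(U))$ that satisfy
$$du=(\operatorname{div}A+F)\,dt+G^k\,dw^k \tag{2.2}$$
when tested against $C_c^\infty(U)$. Here $|A|^2+|F|+|G|^2\in L^1((0,T)\times U)$ almost surely.

We call $u$ a **solution with data $(H,f)$**, where $H,f\ge0$, if
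$$\begin{gathered}2A\cdot\nabla u-|G|^2\ge\delta|\nabla u|^2-H,\qquad |A|^2+|G|^2\le K(|\nabla u|^2+H),\\ |F|\le b|\nabla u|+f.\end{gathered} \tag{2.3}$$
For a **subsolution**, replace $|F|$ by $F$. For a **supersolution**, replace it by $-F$.

The function $b\ge0$ is always assumed to be form-bounded: for some process $g\ge0$,
$$\|b(t)\phi\|_2\le\tfrac\delta4\|\nabla\phi\|_2+g(t)\|\phi\|_2\quad(\phi\in H^1(\mathbb R^d)),\qquad\int_0^Tg^2\,dt\le K. \tag{2.4}$$
The size of the data is measured by
$$\mathcal K_t=\|1_{(0,t)\times U}H\|_*^{1/2}+\|1_{(0,t)\times U}f\|_* .$$

To include zero order terms, we also allow data of the form
$$(H+Vu^2,\ f+V|u|),\qquad V\ge0,\quad\|V\|_*\le K_1. \tag{2.5}$$
In that case $\mathcal K$ is formed from $H$ and $f$ only.

**Theorem 1 (interior estimate).** *There is $c=c(d,\delta,K,\beta)>0$ with the following property. Let $p>0$ and*
$$\alpha=c\,\frac{\log(p+3)}{p+3}. \tag{2.6}$$
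*Let $T\le1$, and let $u$ be a solution on $[0,T]\times B_1$ with data (2.5). Then*
$$E\|u\|^p_{C^\alpha((1/2,T)\times B_{1/2})}\le C\,E\big(\|u\|_{L^2((0,T)\times B_1)}+\mathcal K_T\big)^p,$$
*where $C=C(d,\delta,K,\beta,K_1,p)$.*

The exponent does not depend on $K_1$. By stopping, $u$ is therefore almost surely locally Hölder continuous, with a deterministic exponent, whenever $\|V\|_*$ and $\mathcal K_T$ are almost surely finite.

**Theorem 2 (global estimate).** *Let $D$ be a bounded open set such that, for some $\vartheta>0$,*
$$|B_r(x)\setminus D|\ge\vartheta|B_r|\qquad(x\in\partial D,\ 0<r\le1). \tag{2.7}$$
*Let $T\le T_*$ for a constant $T_*$, and let $u\in L^2(0,T;H_0^1(D))$ be a solution with data (2.5). Suppose that $u(0)\in C^{\alpha_0}(\bar D)$ vanishes on $\partial D$, where $\alpha_0\in(0,1)$. Then for all $p>0$,*
$$E\|u\|^p_{C^\alpha((0,T)\times D)}\le C\,E\big(\|u(0)\|_{C^{\alpha_0}}+\mathcal K_T\big)^p.$$
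*Here $\alpha$ is given by (2.6) with $c=c(d,\delta,K,\beta,\vartheta,\alpha_0)$, and $C$ depends also on $K_1,p,D,T_*$. The same holds on $\mathbb T^d$, with all functions regarded as periodic on $\mathbb R^d$.*

The dependence on $p$ cannot be improved. In particular, no single exponent works for all moments.

**Theorem 3 (optimality).** *Let $u$ solve*
$$du=u_{xx}\,dt+\operatorname{sign}(x)\,u_x\,dw\quad\text{on }\mathbb R,\qquad u(0,x)=xe^{-x^2}.$$
*Then $\sup_t\|u(t)\|_2\le\|u(0)\|_2$ almost surely. However, for every integer $p\ge1$ and $\alpha\in(0,1)$,*
$$E\|u(1)\|^p_{C^\alpha(-1/2,1/2)}=\infty\qquad\text{if }\ \alpha>\frac{37\log_2(4p)}p .$$

Adding dummy variables gives a local example in every dimension.

**Theorem 4 (Harnack inequality).** *Let $u\ge0$ be a solution on $[0,1]\times B_1$ with data $(0,0)$. Then for all $\lambda>0$ and $\varepsilon\in(0,1)$,*
$$P\Big(\sup_{(1/4,1/2)\times B_{1/4}}u>\lambda,\ \inf_{(5/6,1)\times B_{1/4}}u<\varepsilon\lambda\Big)\le C\varepsilon^{c},$$
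*where $c,C>0$ depend only on $d,\delta,K,\beta$.*

**Theorem 5 (nonlinear transport noise).** *Let $a(x,y)$ and $\sigma(x,y)$ be bounded, uniformly Hölder in $x\in\mathbb T^d$, uniformly Lipschitz in $y\in\mathbb R$, and satisfy (1.2). For each $u_0\in C^1(\mathbb T^d)$, the problem*
$$du=\operatorname{div}(a(x,u)\nabla u)\,dt+\sigma^k(x,u)\cdot\nabla u\,dw^k,\qquad u(0)=u_0,$$
*has a unique global solution with paths in $C_tL^2_x\cap L^2_tH^1_x$ on bounded time intervals. Almost surely,*
$$u\in L^p(0,T;W^{1,p}(\mathbb T^d))\cap C^\alpha([0,T]\times\mathbb T^d)\qquad\text{for all }p,T<\infty,\ \alpha<1.$$

The corresponding regularity result in [ASV] requires $\sigma$ to be $C^{3+\varepsilon}$ and independent of $u$.

**The equation of Gyöngy and Krylov.** The equation studied in [GK] has the form
$$du=\big[\operatorname{div}(a\nabla u+\mathsf e u+\mathsf f)+\mathsf b\cdot\nabla u+\mathsf c u+\mathsf f_0\big]dt+(\sigma^k\cdot\nabla u+\nu^ku+\mathsf h^k)\,dw^k.$$
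After halving $\delta$, it satisfies (2.3) with data of the form (2.5), where
$$b=|\mathsf b|,\quad V=C(|\mathsf e|^2+|\nu|^2)+|\mathsf c|,\quad H=C(|\mathsf f|^2+|\mathsf h|^2),\quad f=|\mathsf f_0|.$$
By [GK, Lemma 7.2], their critical drifts satisfy (2.4) when the Morrey constant is small.

The zero order coefficients cannot be taken critical in a continuity theorem. Indeed, for $d\ge3$ and small $\varepsilon$, the unbounded function $|x|^{-\varepsilon}\in H^1_{\rm loc}$ solves $\Delta u+\varepsilon(d-2-\varepsilon)|x|^{-2}u=0$.

## 3. Preliminaries

Constants $c,C$ depend on $d,\delta,K,\beta$ and on any further parameters indicated in the statement being proved.

**Invariance.** The classes above are preserved, with the same constants, by the following operations.

- We may decrease $T$, restart at a stopping time, or condition on an event known at the starting time. Hence our estimates also hold conditionally on the initial $\sigma$-field.
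- We may replace $u$ by $(u-k)/\ell$, where $k$ and $\ell>0$ are known at the starting time. For data $(H,f)$, this divides $\mathcal K$ by $\ell$.
- We may replace $u$ by $u(r^2t,x_0+rx)$ with $r\le1$. This multiplies $\mathcal K$ by at most $r^\beta$, because $\|r^2W(r^2\cdot,r\cdot)\|_*=r^{2\beta}\|W\|_*$.

**Running norms.** Since $u$ is continuous in $L^2$, a bound valid almost everywhere on $(s,t)\times U$, with $s<t$, holds on every time slice in $[s,t]$.

The running norms and oscillations used below, including $\mathcal K_t$, are adapted, nondecreasing and left-continuous. If such a process starts at or below a level and is stopped on first exceeding it, its stopped value is still at most that level.

**Chain rule.** If $\Psi\in C^2$ has bounded first and second derivatives, then $\Psi(u)$ satisfies (2.2) with
$$\tilde A=\Psi'(u)A,\quad\tilde G=\Psi'(u)G,\quad\tilde F=\Psi'(u)F-\tfrac12\Psi''(u)\big(2A\cdot\nabla u-|G|^2\big). \tag{3.1}$$
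This is standard (compare [DG2, §3]). Mollify in $x$, apply Itô's formula, and pass to the limit, using local convergence of $\nabla u,A,G$ in $L^2$ and of $F$ in $L^1$.

A time-dependent $\Psi$ contributes the extra term $\partial_t\Psi$. On a ball, we may test against Lipschitz functions vanishing on the boundary.

The next lemma is a known form of Lenglart's inequality.

**Lemma 3.1.** *Let $X,Y\ge0$ be adapted, nondecreasing and left-continuous. Suppose that $E[X_\tau|\mathcal F_0]\le E[Y_\tau|\mathcal F_0]$ for all stopping times $\tau\le T$. Then*
$$EX_T^\theta\le\frac{\theta^{-\theta}}{1-\theta}EY_T^\theta\qquad(0<\theta<1).$$

*Proof.* Stopping when $Y$ exceeds $\theta\lambda$, on the event $\{Y_0\le\theta\lambda\}$, gives
$$P(X_T>\lambda)\le P(Y_T>\theta\lambda)+\lambda^{-1}E(Y_T\wedge\theta\lambda).$$
Integrate against $\theta\lambda^{\theta-1}d\lambda$. ∎

## 4. Upper bounds

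The first two lemmas adapt the stochastic Moser iteration of [DG1] to our setting. In this section $T\le1$ and $R\le1$.

**Lemma 4.1.** *Let $u$ be a subsolution on $[0,T]\times B_R$ with data $(H,f)$. Let $\Phi\in C^2$ vanish on $(-\infty,0]$, with $\Phi''$ bounded and nondecreasing, and put $z=\sqrt{\Phi(u)}$. Let $\zeta(t,x)\ge0$ be a Lipschitz cutoff, compactly supported in $B_R$ in space, such that $z\zeta=0$ at time $0$. Then*
$$E\mathcal E_T(z\zeta)\le CE\int_0^T\!\!\int\Big[z^2\big(|\nabla\zeta|^2+|\zeta\partial_t\zeta|\big)+\big(\Phi''(u)H+\Phi'(u)f\big)\zeta^2\Big],$$
*with $C$ independent of $\Phi$ and $\zeta$.*

*Proof.* Let $Z(t)$ be the spatial integral on the right. We may assume $E\int_0^TZ<\infty$. Put
$$Y=\|z\zeta\|_2^2,\qquad J=\int\Phi''(u)|\nabla u|^2\zeta^2.$$
Since $\Phi''$ is nondecreasing, $(\Phi')^2\le2\Phi\Phi''$. Hence
$$\|\nabla(z\zeta)\|_2\le\sqrt{J/2}+\sqrt Z.$$

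Apply (3.1) to $\Phi$ and test against $\zeta^2$. To justify this, first cut off $\Phi''$ at infinity, bound $F$ by $b|\nabla u|+f$, and remove the cutoff by dominated convergence. By (2.3) and (2.4),
$$\begin{aligned}dY&\le\Big[-\tfrac\delta2J+CZ+C\sqrt{Z(J+Z)}+\sqrt{2J}\,\|bz\zeta\|_2\Big]dt+dM\\&\le\big[-\tfrac\delta8J+CZ+Cg^2Y\big]dt+dM.\end{aligned}$$
Here $M$ is a local martingale with $d\langle M\rangle\le2KY(J+Z)\,dt$.

Multiply by $\exp(-C\int_0^tg^2)$, which is comparable to $1$, and localize. Taking expectations gives $E\int_0^TJ\le CE\int_0^TZ$. Davis's inequality then gives
$$E\sup Y\le CE\int_0^TZ+CE\Big(\sup Y\int_0^T(J+Z)\Big)^{1/2}\le CE\int_0^TZ+\tfrac12E\sup Y.$$
This proves the lemma. ∎

**Lemma 4.2.** *Let $u$ be a subsolution on $[0,T]\times B_R$ with data (2.5). Put $Q(\rho)=(\rho,T)\times B_{R-\rho}$. For $p>2$, $0<s\le p$ and $0<\rho<R$,*
$$E\|u_+\|^p_{L^\infty(Q(\rho))}\le C(p,s,\rho,K_1)\,E\big(\|u_+\|_{L^s(Q(0))}+\mathcal K_T\big)^p.$$
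*If $u(0)\le0$, the same holds with $Q(\rho)=(0,T)\times B_{R-\rho}$.*

*Proof.* We may assume that the right side is finite. For $m>2$, take $\Phi''(y)=m(m-1)(y_+\wedge n)^{m-2}$. Then
$$y^2\Phi''(y)+y\Phi'(y)\le m^2\Phi(y)\le m^2y^m\qquad(y\ge0).$$
Let $\kappa>0$ and use this at $y=\max(u,\kappa)$. The data term in Lemma 4.1 is then at most
$$m^2W(z^2+\kappa^m)\zeta^2,\qquad W=V+H/\kappa^2+f/\kappa.$$
If $\kappa>\mathcal K_T$, then $\|1_{Q(0)}W\|_*\le K_1+1$. This is a pathwise bound on a Lebesgue integral, so we may apply (2.1) and let $\kappa\downarrow\mathcal K_T$ on each path.

Let $0\le\rho_1<\rho_2\le\rho$. Take a standard cutoff $\zeta$ that equals $1$ on $Q(\rho_2)$ and, before time $T$, vanishes outside $Q(\rho_1)$. Young's inequality lets us absorb the factor $\mathcal E_T(z\zeta)^{1-\beta}$ coming from (2.1), after stopping to make it bounded.

Now let $n\to\infty$ and use the Sobolev inequality $\|\phi\|_{L^{2\chi}}^2\le C\mathcal E(\phi)$, where $\chi=1+2/d$. With
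$$N(m,\rho)=\iint_{Q(\rho)}u_+^m+\mathcal K_T^m,$$
we obtain
$$EN(m\chi,\rho_2)^{1/\chi}\le\Big(\frac{Cm}{\rho_2-\rho_1}\Big)^CEN(m,\rho_1).$$

This holds for every smaller stopping time. Use it with $m=p\chi^j$ and geometrically decreasing gaps between the cylinders. For $j\ge1$, apply Lemma 3.1 with $\theta=\chi^{-j}$. The product of the resulting constants converges, so
$$E\|u_+\|^p_{L^\infty(Q(\rho_2))}\le C(\rho_2-\rho_1)^{-C}EN(p,\rho_1). \tag{4.1}$$

The quantity $N(2\chi,0)$ is almost surely finite. Hence (4.1) and stopping show that $u_+$ is almost surely bounded on $Q(\rho/2)$. By stopping again, we may assume that
$$\psi(r)=E\|u_+\|^p_{L^\infty(Q(r))}$$
is bounded on $[\rho/2,\rho]$.

Insert $\|u_+\|_{L^p}^p\le\|u_+\|_{L^\infty}^{p-s}\|u_+\|_{L^s}^s$ into (4.1). Young's inequality gives
$$\psi(\rho_2)\le\tfrac12\psi(\rho_1)+C(\rho_2-\rho_1)^{-C}E\big(\|u_+\|_{L^s(Q(0))}+\mathcal K_T\big)^p.$$
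Iterate along the values $\frac\rho2(1+\varsigma^i)$, with $\varsigma<1$ close to $1$. Finally, remove the stopping by monotone convergence. ∎

The next lemma says that boundary values are unlikely to affect the interior within a short time.

**Lemma 4.3.** *Let $n\ge1$ and $T\le1/n$. Let $u\le1$ be a subsolution on $[0,T]\times B_1$ with data $(H,f)$. Suppose that $u(0)\le0$ and $\mathcal K_T\le\kappa$ for a constant $\kappa\le1$. Then*
$$P\big(\|u_+\|_{L^\infty((0,T)\times B_{1/2})}>\tfrac14\big)\le C\big(e^{-cn}+\kappa e^{cn}\big).$$

*Proof.* We use an exponential weight of Gaffney type. Choose $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{7/8}$. Put $\zeta=\eta\, e^{-\lambda(|x|-3/4)_+}$. Then
$$|\nabla\zeta|^2\le2\lambda^2\zeta^2+Ce^{-\lambda/4}.$$
In Lemma 4.1 take $\Phi(y)=y_+^4$ for $y\le1$, continued with constant $\Phi''$. By (2.1), the data term is at most $12\iint(H+f)\eta^2\le C\kappa$. So the finite function $y(t)=E\mathcal E_{t\wedge T}(z\zeta)$ satisfies
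$$y(t)\le C_1\lambda^2\int_0^ty(s)\,ds+C(e^{-\lambda/4}+\kappa).$$
With $\lambda=n/(8C_1)$, Gronwall's lemma gives $y(1/n)\le C(e^{-\lambda/8}+\kappa e^{\lambda/8})$. Now apply Lemma 4.2 on $B_{3/4}$ with $p=s=4$, followed by Markov's inequality. ∎

## 5. The weak Harnack inequality

**Proposition 5.1.** *There is $\gamma=\gamma(d,\delta,K,\beta)\in(0,1/2)$ with the following property. Let $T\le1$, and let $v$ be a supersolution on $[0,T]\times B_1$ with data $(H,f)$. Suppose that $v\ge\kappa\ge\mathcal K_T$ for a constant $\kappa>0$. Then*
$$E\big[\|v^{-\gamma}\|_{L^\infty((1/3,T)\times B_{1/2})}\,\big|\,\mathcal F_0\big]\le C\Big(\int_{B_{1/2}}v(0)^\gamma\Big)^{-1}.$$

*Proof.* **Step 1: two functional inequalities.** Let $\varphi=c_d(1-|x|^2)_+$, normalized so that $\mu=\varphi^2dx$ is a probability measure.

The Hessian of $-\log\varphi^2$ on $B_1$ is at least $4I$. The logarithmic Sobolev inequality for uniformly log-concave measures on convex sets (see [BL, §3]) therefore gives
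$$\int z^2\log z^2\,d\mu\le\tfrac12\int|\nabla z|^2d\mu\qquad\text{if }z\in H^1(B_1),\ \int z^2d\mu=1. \tag{5.1}$$

We also need the Hardy inequality
$$\|z\|_{L^2(B_1)}\le C\big(\|\varphi z\|_2+\|\varphi\nabla z\|_2\big). \tag{5.2}$$
To prove it, integrate $\operatorname{div}(x(1-|x|^2)z^2)$ over $B_1$. This gives
$$2\int_{B_1}z^2=\int_{B_1}(1-|x|^2)\big((d+2)z^2+2z\,x\cdot\nabla z\big),$$
and (5.2) follows by Cauchy–Schwarz.

**Step 2: a moving exponent.** Until $\gamma$ is fixed, constants do not depend on it. Choose $q\in C^1[0,1]$ with
$$q(0)=\gamma,\qquad q=-\gamma\text{ on }[1/4,1],\qquad|q|\le\gamma,\qquad|q'|\le10\gamma.$$
Set
$$Y=\int v^q\,d\mu,\qquad\Lambda=\frac{\log Y}q,\qquad z=\frac{v^{q/2}}{\sqrt Y},\qquad\phi=z\varphi.$$
Thus $\|\phi(t)\|_2=1$.

There is no singularity at $q=0$. Indeed, $\Lambda=q^{-1}\log(1+qI)$, where $I=\int q^{-1}(v^q-1)\,d\mu$, and both expressions extend smoothly to $q=0$. Since $v\ge\kappa$, the chain rule applies to $I$. Itô's formula gives
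$$\begin{aligned}d\Lambda=\Big[&\frac{q'}{q^2}\int z^2\log z^2d\mu+\frac{1-q}2\int\frac{2A\cdot\nabla v-|G|^2}{v^2}\phi^2\\&-2\int\frac Av\cdot(z\nabla\varphi)\,\phi+\int\frac Fv\phi^2\Big]dt-\frac q2\,d\langle M\rangle+dM,\end{aligned} \tag{5.3}$$
where $dM=\big(\int v^{-1}G^k\phi^2\big)dw^k$.

On $(0,T)\times B_1$ put $W=H/\kappa^2+f/\kappa$, so that $\|W\|_*\le1$. Define
$$J=\int\frac{|\nabla v|^2}{v^2}\phi^2,\qquad Z=\int W\phi^2.$$
Then $\int|\nabla z|^2d\mu=q^2J/4$ and $d\langle M\rangle\le K(J+Z)\,dt$. By (5.2),
$$\|z\nabla\varphi\|_2+\|\nabla\phi\|_2\le C(1+\gamma\sqrt J). \tag{5.4}$$

By (5.1) and (2.3), the four terms in the bracket in (5.3) are bounded below, respectively, by
$$-2\gamma J,\qquad\tfrac\delta4J-Z,\qquad-2\sqrt{K(J+Z)}\,\|z\nabla\varphi\|_2,\qquad-\sqrt J\,\|b\phi\|_2-Z.$$
Using (2.4) and (5.4), we obtain
$$d\Lambda\ge\big[(\tfrac\delta5-C\gamma)J-C(1+g^2+Z)\big]dt+dM.$$
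Moreover, (2.1) and (5.4) give
$$\int_0^tZ\le\mathcal E_t(\phi)\le C+C\gamma^2\int_0^tJ.$$
In particular, $\langle M\rangle_t\le C(1+\int_0^tJ)$. For $\gamma$ small enough, it follows that for $t\le T$,
$$\Lambda_t-\Lambda_0\ge M_t+\frac\delta8\int_0^tJ-C\ge M_t+\frac\gamma2\langle M\rangle_t-C.$$

The process $\exp(-\gamma M-\frac{\gamma^2}2\langle M\rangle)$ is a supermartingale. Also $e^{-\gamma\Lambda_0}=1/Y_0$, while $e^{-\gamma\Lambda_t}=Y_t$ for $t\ge1/4$. Hence
$$E\Big[1_{\{t\le T\}}\int v(t)^{-\gamma}d\mu\,\Big|\,\mathcal F_0\Big]\le C\Big(\int v(0)^\gamma d\mu\Big)^{-1},\qquad t\in[1/4,1]. \tag{5.5}$$

**Step 3: the supremum.** By (3.1), $\tilde v=v^{-\gamma/4}$ is a subsolution with data $(W\tilde v^2,W\tilde v)$. Apply Lemma 4.2 to it on $[1/4,T]\times B_{3/4}$, with $p=s=4$, $K_1=1$ and $\rho=1/12$. Together with (5.5), this proves the proposition. ∎

**Proof of Theorem 4.** We may take $\lambda=1$. Let $S$ be the first time $t\le1/2$ at which $\int_{B_{1/2}}u(t)^\gamma\ge\varepsilon^{\gamma/2}$, and let $S=\infty$ if there is none.

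Lemma 4.2 on $[0,S\wedge\frac12]\times B_{1/2}$, with $s=\gamma$ and $p=4$, gives
$$P\Big(S=\infty,\ \sup_{(1/4,1/2)\times B_{1/4}}u>1\Big)\le C\varepsilon^2.$$
On $\{S\le1/2\}$, apply Proposition 5.1 to $u+\varepsilon$, restarted at $S$. Since $S+1/3\le5/6$,
$$P\Big(S\le\tfrac12,\ \inf_{(5/6,1)\times B_{1/4}}u<\varepsilon\Big)\le C(2\varepsilon)^\gamma\varepsilon^{-\gamma/2}.$$
Adding the two bounds proves the theorem. ∎

We will need the weak Harnack inequality on short cylinders.

**Lemma 5.2.** *In Proposition 5.1, suppose also that $T\le1/n$ for an integer $n\ge1$, and that*
$$|\{v(0)\ge1/4\}\cap B_{3/4}|\ge\vartheta_0>0.$$
*Then, with $C=C(\vartheta_0)$,*
$$E\|v^{-\gamma}\|_{L^\infty((3/(4n),T)\times B_{1/2})}\le e^{Cn}.$$

*Proof.* Put $\rho=1/(8n)$ and $t_j=j\rho^2/3$. Then $t_{144n}=3/(4n)$ and $t_{192n}=1/n$. For $x\in B_{3/4}$, let
$$I_j(x)=E\|v^{-\gamma}\|_{L^\infty((t_{j-1},\,t_j\wedge T)\times B_{\rho/2}(x))}.$$
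On $\{T>t_j\}$, restart at $t_j$ and apply Proposition 5.1 rescaled to $B_\rho(x)$. If $|x-x'|\le\rho/4$, then $B_{\rho/4}(x)\subset B_{\rho/2}(x')$. Therefore
$$I_{j+2}(x)+I_{j+3}(x)\le CI_j(x')\qquad(j\ge1). \tag{5.6}$$

Cover $B_{3/4}$ by at most $C\rho^{-d}$ balls $B_{\rho/2}(y)$ with $y\in B_{3/4}$. In one of them, the set $\{v(0)\ge1/4\}$ has density at least $c\vartheta_0$. This ball can be chosen $\mathcal F_0$-measurably, so by conditioning we may take it to be deterministic. Proposition 5.1 gives $I_2(y)+I_3(y)\le C$.

Every integer $j\in(144n,192n]$ is a sum of between $48n$ and $96n$ terms equal to $2$ or $3$. Since $(48n-1)\rho/4>5/4$, iterating (5.6) along a segment from $y$ gives $I_j(x)\le C^{96n}$ for every $x\in B_{1/2}$. Summing over a cover by at most $Cn^{d+1}$ small cylinders proves the lemma. ∎

## 6. Decay of oscillation

Let $n\ge1$ be an integer, let $T\le1/n$, and let $u$ be a solution on $[0,T]\times B_1$ with data $(H,f)$. Write
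$$Q'=(\tfrac3{4n},T)\times B_{1/2},\qquad O=\operatorname{osc}_{(0,T)\times B_1}u,\qquad O'=\operatorname{osc}_{Q'}u.$$

**Proposition 6.1 (good-$\lambda$ inequality).** *There are $L,C,c_0>0$, independent of $n$, such that for $0<h\le e^{-Ln}$ and $\lambda>0$,*
$$P\big(O'>(1+2h)\lambda,\ O\le(1+4h)\lambda,\ \mathcal K_T\le h^2\lambda\big)\le Ce^{-c_0n}P(O>\lambda). \tag{6.1}$$

*Proof.* We may assume that $T>0$ and $\lambda=1$. Let $\mathcal B$ be the event on the left.

Let $O(t)$ be the oscillation on $[0,t\wedge T]\times B_1$, with $O(0)=\operatorname{osc}_{B_1}u(0)$. Define
$$S=\inf\{t:O(t)>1\},\qquad T'=T\wedge\inf\{t:O(t)>1+4h\text{ or }\mathcal K_t>h^2\}.$$
The event $\Gamma=\{S<T'\}$ belongs to $\mathcal F_S$. By left-continuity,
$$\mathcal B\subset\Gamma\cap\{T'=T\},\qquad\Gamma\subset\{O>1\}.$$
It therefore suffices to prove $P(\mathcal B)\le Ce^{-c_0n}P(\Gamma)$.

On $\Gamma$ we have $O(T')\le1+4h$ and $\mathcal K_{T'}\le h^2$. Let $m$ and $M$ be the infimum and supremum of $u$ on $[0,S]\times B_1$, and put
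$$\ell=1+4h-(M-m)\ge0.$$
These three variables are $\mathcal F_S$-measurable, and
$$m-\ell\le u\le M+\ell\quad\text{on }[0,T']\times B_1. \tag{6.2}$$
We split $\Gamma$ into two $\mathcal F_S$-measurable parts and condition on each.

*Case 1: $M-m\le1$.* Then $\ell\ge4h$. After restarting at $S$, both $(u-M)/\ell$ and $(m-u)/\ell$ satisfy the hypotheses of Lemma 4.3 up to time $T'$, with $\kappa=h$. Outside an event of conditional probability at most $C(e^{-cn}+he^{cn})$, we therefore have
$$m-\ell/4\le u\le M+\ell/4\quad\text{on }[0,T']\times B_{1/2}.$$
If also $T'=T$, this implies
$$O'\le M-m+\frac\ell2=\frac{(M-m)+1+4h}2\le1+2h,$$
so $\mathcal B$ does not occur.

*Case 2: $M-m>1$.* Then $\ell<4h$, and left-continuity forces $S=0$.

The two functions $u-m+\ell$ and $M+\ell-u$ have sum greater than $1$. So one of them, which we call $v$, satisfies $v(0)\ge1/2$ on at least half of $B_{3/4}$. The choice is $\mathcal F_0$-measurable.

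By (6.2), $0\le v\le1+8h$ up to time $T'$. On $\mathcal B$ we must therefore have $\inf_{Q'}v<6h$. Lemma 5.2, applied to $v+h$ up to time $T'$, bounds the conditional probability of $\mathcal B$ by $(7h)^\gamma e^{Cn}$.

For $L$ large enough, the bounds in both cases are at most $Ce^{-c_0n}$. ∎

**Proposition 6.2 (contraction).** *There are $c_1>0$ and $p_0>2$ with the following property. For every $p\ge p_0$ there is $n=n(p)$ such that*
$$E(O')^p\le p^{-c_1}EO^p+C_pE\mathcal K_T^p. \tag{6.3}$$

*Proof.* By (6.1),
$$P(O'>(1+2h)\lambda)\le P(O>(1+4h)\lambda)+Ce^{-c_0n}P(O>\lambda)+P(\mathcal K_T>h^2\lambda).$$
Integrating against $p\lambda^{p-1}d\lambda$ gives
$$E(O')^p\le\Big[\Big(\frac{1+2h}{1+4h}\Big)^p+Ce^{-c_0n}(1+2h)^p\Big]EO^p+\Big(\frac{1+2h}{h^2}\Big)^pE\mathcal K_T^p.$$
Choose
$$n=\Big\lfloor\frac{\log p}{2L}\Big\rfloor,\qquad h=\frac{c_0n}{4p}.$$
For large $p$, we have $h\le p^{-1/2}\le e^{-Ln}$ and $h\le1/4$. The bracket is then at most
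$$e^{-hp}+Ce^{-c_0n+2hp}=e^{-c_0n/4}+Ce^{-c_0n/2}\le p^{-c_1}.\qquad∎$$

**Proof of Theorem 1.** First let $p\ge p_0$. Put $q=c_1\log_2p$, and enlarge $p_0$ so that
$$2(d+3)\le q\le\beta p-1.$$
Let $X=\|u\|_{L^2((0,T)\times B_1)}+\mathcal K_T$, and assume $EX^p<\infty$.

By Lemma 4.2 applied to $\pm u$, the variable $N=\|u\|_{L^\infty((1/4,T)\times B_{3/4})}$ satisfies $EN^p\le CEX^p$. On this cylinder we now regard the whole of (2.5) as data. Its size is at most $\mathcal K_T+CN$.

For $\mathbf z=(t,x)\in[1/2,1]\times\bar B_{1/2}$ and $k\ge2$, put
$$Q_r(\mathbf z)=(t-r^2/n,\ t\wedge T)\times B_r(x),\qquad a_k=E\big(\operatorname{osc}_{Q_{2^{-k}}(\mathbf z)}u\big)^p.$$
After restarting and rescaling, (6.3) gives
$$a_{k+1}\le2^{-q}a_k+C2^{-k\beta p}EX^p. \tag{6.4}$$
Hence $a_k\le C2^{-kq}EX^p$, uniformly in $\mathbf z$.

For each $k$, choose a deterministic grid $\mathcal G_k$ of at most $C2^{k(d+2)}$ such points $\mathbf z$. Choose it so that any two points of $(1/2,T)\times B_{1/2}$ at parabolic distance at most $2^{-k}/C$ lie in a common $Q_{2^{-k}}(\mathbf z)$. Define
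$$\Xi^p=\sum_{k\ge2}2^{kq/2}\sum_{\mathbf z\in\mathcal G_k}\big(\operatorname{osc}_{Q_{2^{-k}}(\mathbf z)}u\big)^p.$$
Then
$$E\Xi^p\le C\sum_k2^{k(d+2-q/2)}EX^p\le CEX^p.$$

Every grid cylinder at level $k$ has oscillation at most $\Xi\,2^{-kq/(2p)}$. Comparing values at Lebesgue points, we find that $u$ has a representative with
$$\|u\|_{C^{q/(2p)}((1/2,T)\times B_{1/2})}\le C(\Xi+N).$$
By $L^2$-continuity, it represents $u(t)$ for every $t$ in this interval. Since $q/(2p)=c_1\log_2p/(2p)$, the theorem follows for $p\ge p_0$.

The estimate for $p_0$ holds for all smaller stopping times. So Lemma 3.1 gives the estimate for $p<p_0$, with the exponent obtained for $p_0$. Decreasing $c$ yields (2.6) for all $p$. ∎

## 7. Proof of Theorem 2

We treat the Dirichlet problem. On the torus the same proof applies without Steps 1 and 2. By Lemma 3.1, it suffices to consider large $p$.

Extend $u,A,F,G$ and the data by zero outside $D$. Put $X=\|u(0)\|_{C^{\alpha_0}}+\mathcal K_T$, and assume $EX^p<\infty$.

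**Step 1: the chain rule across the boundary.** We claim that if $\Psi'(0)=0$, then (3.1) holds on every ball of $\mathbb R^d$.

Multiply the test function by $\eta_\varepsilon=1\wedge(\varepsilon^{-1}\operatorname{dist}(x,D^c)-1)_+$. Since $|\Psi'(u)|\le C|u|$, the term containing $\nabla\eta_\varepsilon$ is bounded by
$$C\varepsilon^{-1}\|u\|_{L^2(\Sigma_\varepsilon)}\|A\|_{L^2(\Sigma_\varepsilon)},\qquad\Sigma_\varepsilon=(0,T)\times\{x\in D:\operatorname{dist}(x,\partial D)<2\varepsilon\}.$$
Cover this strip, with bounded overlap, by balls of radius $3\varepsilon$ centered on $\partial D$. Condition (2.7) and Poincaré's inequality give
$$\|u\|_{L^2(\Sigma_\varepsilon)}\le C\varepsilon\|\nabla u\|_{L^2((0,T)\times D)}.$$
So the extra term tends to zero. Outside $D$, the function $\Psi(u)$ is constant in time, and the claim follows. The same argument applies after restarting, with shifts and scalings of $u$ known at the starting time.

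The proofs in Section 4 use the chain rule only for functions vanishing on $(-\infty,0]$. Thus Lemmas 4.1–4.3 apply on every ball to $(\pm u-k)/\ell$, provided $k\ge0$ and $\ell>0$.

**Step 2: contraction at the boundary.** Suppose that, after rescaling, $|B_{3/4}\setminus D|\ge\vartheta_0>0$. We claim that Propositions 6.1 and 6.2 hold for the extended function, with constants depending also on $\vartheta_0$.

In the proof of Proposition 6.1 we now have $m\le0\le M$. So Case 1 is unchanged, by Step 1.

In Case 2 we may assume $M\ge1/2$, changing the sign of $u$ if necessary. Put $v=M+\ell-u$. Choose a smooth, concave, nondecreasing function $\Theta$ that equals the identity on $(-\infty,1/4]$ and is constant on $[1/2,\infty)$.

By Step 1, $\Theta(v)$ is a nonnegative supersolution on the whole ball up to time $T'$, with data $(H,f+CH)$. For large $L$, these data have size at most $h^2+Ch^4\le h$. Moreover, $\Theta(v)\ge1/4$ outside $D$, and $\Theta(v)\le v$ everywhere.

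Applying Lemma 5.2 to $\Theta(v)+h$ completes Case 2. Proposition 6.2 follows as before.

**Step 3: the supremum.** Apply Lemma 4.2 to $\pm u-\|u(0)\|_\infty$ on finitely many balls covering $\bar D$. These functions have data of the form (2.5), with potential $2V$ and size at most $CX$.

Taking $s=2$ and stopping shows that $u$ is almost surely bounded up to time $T\wedge1$. Taking $s=p$ gives, for stopping times $\tau\le T\wedge1$,
$$E\|u\|^p_{L^\infty((0,\tau)\times D)}\le CEX^p+CE\int_0^\tau\|u(t)\|_\infty^p\,dt.$$
Localize, apply Gronwall's lemma, and repeat on successive unit time intervals. This yields
$$E\|u\|^p_{L^\infty((0,T)\times D)}\le CEX^p.$$
From now on we regard the whole of (2.5) as data. Its size has $p$-th moment at most $CEX^p$.

**Step 4: the initial time.** Let $x\in\bar D$, $r\le1/4$ and $R=2\sqrt r$. Put $k=\sup_{B_R(x)}u(0)$. Either $B_R(x)\subset D$ or $k\ge0$, so Lemma 4.2 applies to $u-k$ on $[0,r^2\wedge T]\times B_R(x)$.

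After rescaling to $B_1$, the time interval has length at most $r/4$. Taking $s=2$ gives
$$E\|(u-k)_+\|^p_{L^\infty((0,r^2\wedge T)\times B_r(x))}\le C(\sqrt r+R^\beta)^pEX^p.$$
The same argument applies to $-u$. Since $\operatorname{osc}_{B_R(x)}u(0)\le CR^{\alpha_0}X$, we get
$$E\big(\operatorname{osc}_{(0,r^2\wedge T)\times B_r(x)}u\big)^p\le Cr^{\alpha_1p}EX^p,\qquad\alpha_1=\tfrac12\min(\alpha_0,\beta). \tag{7.1}$$

**Step 5: iteration.** Take $\vartheta_0=\vartheta|B_{1/4}|$, and choose $L,c_0$ to be valid both in the interior and at the boundary. Define $q$ and $a_k$ as in the proof of Theorem 1, now for $\mathbf z=(t,x)\in(0,T_*]\times\bar D$, with the cylinders restricted to positive times. Take $p$ so large that also $q\le\alpha_1p$.

Let $r=2^{-k}$. If $r^2/n>t$, then (7.1) gives $a_k\le C2^{-kq}EX^p$.

If $r^2/n\le t$, then (6.4) holds in each of two situations:

- $r\le\operatorname{dist}(x,\partial D)$, by Proposition 6.2;
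- $r\ge2\operatorname{dist}(x,\partial D)$, by Step 2, because $B_{3r/4}(x)$ contains a ball of radius $r/4$ centered on $\partial D$.

At most one value of $k$ lies between these situations. For that value, and for the last $k$ with $r^2/n>t$, use $a_{k+1}\le a_k$.

Hence $a_k\le C2^{-kq}EX^p$ for all $k\ge2$, uniformly in $\mathbf z$. The grid argument of Section 6 completes the proof. ∎

## 8. Proof of Theorem 3

The example is the odd reflection of the half-line problem studied by Krylov [Kr1]. Its moments lead to the Brownian pursuit problem, whose survival exponent is known to grow logarithmically in the number of pursuers, by work of Kesten and of Li and Shao (see [LS]). We prove the bound we need directly.

Let $u$ be the variational solution of $du=u_{xx}\,dt+u_x\,dw$ on $(0,\infty)$, with zero boundary condition and initial value $u_0(x)=xe^{-x^2}$.

Its odd extension solves the equation in Theorem 3. Indeed, for even test functions both sides of the weak formulation vanish, and odd test functions restrict to elements of $H_0^1(0,\infty)$.

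Since $\int_0^\infty uu_x\,dx=0$, Itô's formula gives the pathwise identity
$$\|u(t)\|_2^2+\int_0^t\|u_x\|_2^2\,ds=\|u_0\|_2^2.$$
Consequently, the function
$$m(t,x_1,\dots,x_p)=E\prod_{i=1}^pu(t,x_i)$$
belongs to $C_tL^2\cap L^2_tH_0^1$ on $(0,\infty)^p$. Itô's product rule, applied with product test functions, shows that
$$\partial_tm=\sum_i\partial_i^2m+\sum_{i<j}\partial_i\partial_jm.$$

The operator on the right generates the process $Z_t^i=x_i+W^0_t+W^i_t$, where $W^0,\dots,W^p$ are independent Brownian motions. By uniqueness for this deterministic Dirichlet problem,
$$m(t,x)=E\Big[\prod_iu_0(Z_t^i);\ Z_s^i>0\text{ for all }i\text{ and }s\le t\Big].$$
By continuity and positivity, $m\ge c_p>0$ on $[1/2,1]\times[1,2]^p$.

Suppose $Z$ starts in $[r,2r]^p$, and put $L=32\log(4p)$. Consider the event that, for all $s\le r^2/L$,
$$|W^i_s|\le\frac r4\quad(1\le i\le p),\qquad\Big|W^0_s-\frac{3L}{2r}s\Big|\le\frac r4.$$
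On this event all the $Z^i$ stay positive, and $Z_{r^2/L}\in[2r,4r]^p$.

A Brownian motion leaves $[-r/4,r/4]$ by time $r^2/L$ with probability at most $2e^{-L/32}=1/(2p)$. By the Cameron–Martin formula and symmetry, the shift of $W^0$ multiplies the probability of staying in the tube by at least $e^{-9L/8}$. So the event has probability at least
$$e^{-9L/8}\Big(1-\frac1{2p}\Big)^{p+1}\ge(4p)^{-37}.$$

Apply this successively with $r=2^{-k},\dots,2^{-1}$. The total time is less than $1/2$. By the Markov property,
$$m(1,x)\ge c_p(4p)^{-37k}\qquad\text{on }[2^{-k},2^{1-k}]^p.$$

Let $N=\|u(1)\|_{C^\alpha(-1/2,1/2)}$. By oddness, $|u(1,x)|\le Nx^\alpha$ for $0<x<1/2$. Hence, for all $k\ge3$,
$$EN^p\ge c_p\,2^{(k-1)\alpha p}(4p)^{-37k}.$$
The right side tends to infinity if $\alpha p>37\log_2(4p)$. ∎

## 9. Proof of Theorem 5

Fix a deterministic $T$. We use the following linear result [AV, Theorem 1.2 and §5]; see [Kr2] for the $W^{1,p}$ theory on $\mathbb R^d$.

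> Suppose that the coefficients of (1.1) on $\mathbb T^d$ satisfy (1.2). Suppose also that they are bounded in some spatial Hölder space, uniformly in $(t,\omega)$, and that $u_0\in C^1$. Then for $p>2$ and $0\le\theta<1/2$, the solution belongs to $L^p(\Omega;H^{\theta,p}(0,T;H^{1-2\theta,p}))$. Its norm is bounded in terms of these parameters and bounds.

**Regularity.** Every solution is Hölder continuous by Theorem 2. Stop when its running Hölder norm exceeds a large level, and freeze the coefficients after that time. The linear result then applies, and linear uniqueness identifies its solution with $u$ up to the stopping time.

Letting the level tend to infinity and using Sobolev embedding gives the stated regularity. In particular, $|\nabla u|^2\in L^{d+2}((0,T)\times\mathbb T^d)$. So $\|1_{(0,T)}|\nabla u|^2\|_*<\infty$ for $\beta=1/2$.

**Uniqueness.** Let $e=u-\tilde u$ be the difference of two solutions. After halving $\delta$, it is a solution with data $(Ve^2,0)$, where $V=C|\nabla\tilde u|^2$. Since $e(0)=0$, Theorem 2 and stopping give $e=0$.

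**Existence.** Let $u^j$ solve the equation with coefficients evaluated at
$$\hat u^j(t)=u^j((t-1/j)_+).$$
The linear variational theory constructs $u^j$ step by step in time.

By Theorem 2, the $u^j$ are bounded in probability in a fixed Hölder space. In particular, $\hat u^j-u^j\to0$ uniformly, in probability. The stopping argument above shows that $\nabla u^j$ is bounded in probability in $L^{2(d+2)}((0,T)\times\mathbb T^d)$.

The difference $e=u^i-u^j$ is a solution with data $(H+Ve^2,0)$, where
$$V=C|\nabla u^j|^2,\qquad H=V\big(|\hat u^i-u^i|^2+|\hat u^j-u^j|^2\big).$$
Here $\|V\|_*$ is bounded in probability, and $\|H\|_*\to0$ in probability as $i,j\to\infty$.

Stop when the running norm of $V$ exceeds a large constant, or that of $H$ exceeds a small one. Theorem 2 then shows that $\sup|e|\to0$ in probability.

Itô's formula for $\|e\|_2^2$ gives, for every stopping time $\tau\le T$,
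$$E\int_0^\tau\|\nabla e\|_2^2\,dt\le CE\int_0^\tau\!\!\int(H+Ve^2).$$
Hence $\nabla e\to0$ in $L^2$ in probability. So $u^j$ converges in probability in $C([0,T]\times\mathbb T^d)\cap L^2(0,T;H^1)$, and the limit solves the equation. Since $T$ was arbitrary, uniqueness gives a global solution. ∎
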